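\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Tu}{\mathcal T}
\newcommand{\De}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\ft}[1]{\widehat{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\relint}{relint}

\begin{document}

\title{Delsarte's extremal problem on convex bodies\\ close to a tile}
\author{Claude}
\date{Autonomous unpublished manuscript}
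\maketitle

{\small\tableofcontents}

\begin{abstract}
Let $K\subset\RR^d$ be a $0$-symmetric convex body and $\Om$ the interior
of $2K$. The Delsarte constant $\De(\Om)$ is the supremum of $\int f$ over
positive definite functions with $f(0)=1$ and $f\le0$ outside $\Om$. Every
packing of translates of $K$ bounds $\De(\Om)$ from above. Equivalently,
$\De(\Om)$ gives the linear programming bound for the packing density. This
estimate was known to be attained for tiles, for balls in dimensions $2$,
$8$ and $24$, and for bodies derived from these.

We prove that in every dimension $d\ge2$ it is attained on a nonempty open
set of convex bodies, in the $C^2$ topology. The set contains the bodies
$\sum_{i<j}|x_i-x_j|^p\le1$ for all large $p$. For each body in it, one
lattice packing is densest among all packings by translates and is the only
densest periodic packing. The extremal function is twice differentiable and
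supported in a thin neighborhood of $\Om$.

We also solve Delsarte's problem for all small truncations of a
parallelohedron whose ridges each lie in three tiles. This class includes
the Voronoi cell of a generic lattice.
\end{abstract}

\section{Introduction}

\subsection{The Delsarte problem}

The following question is the Euclidean form of an extremal problem that
Delsarte \cite{Del} introduced in coding theory.

\begin{problem}
Let $\Om\subset\RR^d$ be a bounded, open, $0$-symmetric neighborhood of $0$.
Call $f:\RR^d\to\RR$ \emph{admissible} if it is continuous, integrable and
positive definite, $f(0)=1$, and $f\le0$ outside $\Om$. Determine
\[
\De(\Om):=\sup\Big\{\int f~:~f\text{ is admissible}\Big\}.
\]
\end{problem}

If $f$ is required to be supported in $\Om$, we get Tur\'an's problem, which
goes back to Siegel \cite{Sie}. Its extremal value is denoted by $\Tu(\Om)$.

Both constants are estimated by packings. Suppose that $\Gamma\subset\RR^d$
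satisfies $\Om\cap(\Gamma-\Gamma)=\{0\}$ and has positive uniform asymptotic
upper density
\[
\overline D^{\#}(\Gamma):=\limsup_{R\to\infty}\ \sup_x
\frac{\#(\Gamma\cap B(x,R))}{|B(x,R)|}.
\]
Then
\begin{equation}\label{eq:packing}
\Tu(\Om)\le\De(\Om)\le 1/\overline D^{\#}(\Gamma).
\end{equation}
For $\Tu$ this is due to Kolountzakis and R\'ev\'esz \cite{KR} in the
classical groups, and to R\'ev\'esz \cite{Rev} in all locally compact abelian
groups. Berdysheva and R\'ev\'esz \cite{BR} treat $\De$ in the same
generality.

Let $K$ be a $0$-symmetric convex body and $\Om=\inte 2K$. The condition on
$\Gamma$ then says that $K+\Gamma$ is a packing. Write $\delta_L(K)$ and
$\delta_T(K)$ for the largest densities of lattice packings and of arbitrary
packings by translates. Read backwards, \eqref{eq:packing} is the linear
programming bound of Cohn and Elkies \cite{CE}:
\begin{equation}\label{eq:LP}
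\delta_L(K)\le\delta_T(K)\le |K|/\De(\Om).
\end{equation}

\begin{definition}
The body $K$ is \emph{sharp} if both inequalities in \eqref{eq:LP} are
equalities. Equivalently, $\De(\Om)$ is the least determinant of a lattice
meeting $\Om$ only in $0$.
\end{definition}

For a sharp body, Delsarte's problem and the translative packing problem are
solved together. The notion is invariant under invertible linear maps.

\subsection{Known cases of equality}

A convex body that tiles by translations is sharp. Indeed, Arestov and
Berdysheva \cite{AB} showed that already $\Tu(\Om)=|K|$ in this case. The
main theorem of \cite{Rev} extends their result to general groups.

Beyond tiles, each example has needed a special construction. The ball is
sharp in dimension $8$ by Viazovska \cite{Via}, and in dimension $24$ by
Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. A recent preprint
\cite{OAI} settles the disc. Further examples follow from these by taking
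products with tiles, or by enlarging a body without destroying its optimal
packing. In the other direction, Li \cite{Li} showed that the ball is not
sharp in dimensions $3$, $4$ and $5$. Numerical bounds for superballs and for
several solids in $\RR^3$ are given in \cite{DGOV}.

The closest general result is due to Kolountzakis, Lev and Matolcsi
\cite{KLM}. They proved that $\De(\Om)>|K|$ whenever the convex body $K$
does not tile, but their argument does not give the value of $\De(\Om)$.

We know of no earlier open family of sharp bodies, and of no smooth strictly
convex sharp body outside dimensions $2$, $8$ and $24$. Even the equality
$\delta_T=\delta_L$, which always holds in the plane \cite{Rog}, is known for
few bodies when $d\ge3$. See \cite{FT} for a survey of packing in higher
dimensions.

\subsection{Sharpness on an open set}

Identify $\RR^d$ with $\{x\in\RR^{d+1}:\sum x_i=0\}$ and put
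\[
K_p:=\Big\{x~:~\sum_{i<j}|x_i-x_j|^p\le1\Big\}\qquad(p>2).
\]
These bodies are strictly convex and have $C^2$ boundary. The boundary is
algebraic when $p$ is an even integer. By a \emph{$C^2$-neighborhood} of a
symmetric body we mean a neighborhood in the space of symmetric convex bodies
with $C^2$ gauge, the distance being the $C^2$ distance of the gauges on the
unit sphere.

\begin{theorem}\label{th:open}
Let $d\ge2$ and $\eta>0$. For all sufficiently large $p$, the body $K_p$ has
a $C^2$-neighborhood in which every body $K$ has the following properties.
\begin{itemize}
\item[(i)] $K$ is sharp. In particular $\delta_T(K)=\delta_L(K)$.
\item[(ii)] The densest periodic packing by translates of $K$ is unique up to
translation, and it is a lattice packing. For $K=K_p$ the lattice is a dilate
of the root lattice $A_d$.
\item[(iii)] Delsarte's problem for $\Om=\inte 2K$ has an extremal function
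of class $C^2$ supported in $(1+\eta)\Om$.
\end{itemize}
\end{theorem}

Thus the packing bound \eqref{eq:packing} gives the exact Delsarte constant
for an open set of bodies in every dimension. By (iii), the extremal function
violates the support condition of Tur\'an's problem only in a thin shell.

The central statement is Theorem \ref{th:main} in \S\ref{sec:near}. It
constructs extremal functions near any parallelohedron whose ridges each lie
in three tiles. We start from the convolution square of the tile, which is
extremal for the tile itself, and smooth it. We then correct it so that it
becomes negative on the boundary of the doubled tile, except at lattice
points. The construction uses neither modular forms nor numerical
computation.

Section \ref{sec:structure} collects the structural tools. The construction
and the proof of Theorem \ref{th:open} are in Section \ref{sec:lower}.

\section{Structural properties -- packing, parallelohedra and lattice
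sums}\label{sec:structure}

We use the Fourier transform $\ft f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$.
The dual of a lattice $\La$ is $\La^*$, and $B(x,r)$ is an open Euclidean
ball.

\subsection{Packing}

We recall the proof of \eqref{eq:packing} together with its case of
equality. Both are standard, cf.\ \cite{CE,BR}.

\begin{proposition}\label{prop:packing}
Let $f$ be admissible for $\Om$, and let $\Om\cap(\Gamma-\Gamma)=\{0\}$.
Then $\overline D^{\#}(\Gamma)\int f\le1$.

Suppose in addition that $f$ has compact support, and that $\int f=\det\La$
and $\ft f>0$ off $\La^*$ for some lattice $\La$. If $\Gamma$ is periodic
with density $1/\det\La$, then $\Gamma$ is a translate of $\La$.
\end{proposition}

\begin{proof}
Assume $\varrho:=\overline D^{\#}(\Gamma)>0$. Take balls $B$ with radii
tending to infinity such that $c:=\#(\Gamma\cap B)/|B|\to\varrho$. Let
$\nu=\delta_{\Gamma\cap B}-c1_B$. Since $\Gamma$ is uniformly discrete and
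$f\in L^1$,
\[
0\le\frac1{|B|}\iint f(x-y)\,d\nu(x)\,d\nu(y)\le c-c^2\int f+o(1).
\]
This gives the first claim.

For the second, write $\Gamma=\Gamma_0+\{x_1,\dots,x_k\}$ with a lattice
$\Gamma_0$ and distinct cosets. A continuous periodic function with
nonnegative Fourier coefficients is the sum of its Fourier series. Hence
\[
k\ge\sum_{i,j}\sum_{z\in\Gamma_0}f(x_i-x_j+z)
=\frac1{\det\Gamma_0}\sum_{\xi\in\Gamma_0^*}\ft f(\xi)
\Big|\sum_je^{2\pi i\xi\cdot x_j}\Big|^2 .
\]
The term $\xi=0$ equals $k$, so all other terms vanish. The Fourier
coefficients of $\delta_\Gamma$ therefore vanish off $\La^*$, and $\Gamma$ is
invariant under $\La$. By its density it is a single coset.
\end{proof}

\subsection{Parallelohedra}

Let $P$ be a parallelohedron, that is, a convex body tiling $\RR^d$ by
translations, where $d\ge2$. By the theorem of Venkov \cite{Ven} and McMullen
\cite{McM}, $P$ is a centrally symmetric polytope and has a face-to-face
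lattice tiling $P+\La$. We center $P$ at $0$. Put
\[
X:=\RR^d\setminus\inte 2P,\qquad \M:=\La\cap\partial(2P).
\]
Then $y\in X$ exactly when $P$ and $P+y$ have disjoint interiors. In
particular $\La\setminus\{0\}\subset X$, and $\M$ indexes the tiles touching
$P$.

Let $\N\subset\M$ be the set of $\la$ for which $F_\la:=P\cap(P+\la)$ is a
facet. The set $\N$ generates $\La$. The facet $F_\la$ has center $\la/2$,
and $F_\la-\la=-F_\la$. Let $n_\la$ be its outer unit normal, and set
\[
\gamma_\la:=\frac{|F_\la|}{2|P|}\,n_\la\quad(\la\in\N),\qquad
\gamma_\mu:=0\quad(\mu\in\M\setminus\N).
\]
The divergence theorem gives
\begin{equation}\label{eq:eutaxy}
\sum_{\la\in\N}\la\otimes\gamma_\la=I .
\end{equation}

\begin{definition}
The parallelohedron $P$ is \emph{$2$-primitive} if each ridge, that is, each
face of dimension $d-2$, lies in exactly three tiles.
\end{definition}

In the plane these are the centrally symmetric hexagons. In any dimension the
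Voronoi cell of a generic lattice is primitive \cite{Vor}, and so it is
$2$-primitive. We need two consequences of the definition.

\begin{lemma}\label{l:geometry}
Let $P$ be $2$-primitive.
\begin{itemize}
\item[(i)] If $\la,\mu\in\N$ and $F_\la\cap F_\mu$ is a ridge, then
$n_\mu\cdot\la>0$.
\item[(ii)] If $\mu\in\M\setminus\N$, then $\dim(P\cap(P+\mu))\le d-3$.
\end{itemize}
\end{lemma}

\begin{proof}
The three tiles at a ridge $R=F_\la\cap F_\mu$ are $P$, $P+\la$ and $P+\mu$.
This proves (ii). For (i), take $x\in\relint R$. As $x-\la\in P$, we have
$n_\mu\cdot\la\ge0$. If equality held, the ridge $R-\la$ would lie in
$F_{-\la}\cap F_\mu$. Then $P\cup(P+\la)$ would be a half-space near $x$. The
third tile would fill the other half-space, although $x$ lies on one of its
ridges.
\end{proof}

\subsection{Corrections at lattice points}

Our function must take prescribed values and gradients at lattice points. We
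shall pay for all corrections with one positive definite function $W$.

Write $\delta(\xi):=\dist(\xi,\La^*)$, and fix $r>0$ with $B(0,2r)\subset P$.
Let $\omega_1\in C_c^\infty(B(0,r/2))$ be even, nonnegative and nonzero. Let
$G$ be the Bessel kernel with $\ft G=(1+|\xi|^2)^{-d-2}$. It is positive and
of class $C^2$. Let $w$ be the multiple of $(\omega_1*\omega_1)G$ with
$w(0)=1$. Then $w\in C^2$ is even, nonnegative and supported in $B(0,r)$.
Moreover $\ft w$ is a positive multiple of $\ft\omega_1^{\,2}*\ft G$, so
$\ft w\ge c(1+|\xi|)^{-2d-4}$. Put
\[
W:=\sum_{\la\in\N}\big(w-w(\cdot-\la)\big).
\]
Since $\N$ generates $\La$,
\begin{equation}\label{eq:W}
\ft W(\xi)=\ft w(\xi)\sum_{\la\in\N}(1-\cos2\pi\la\cdot\xi)
\ge c\,\delta(\xi)^2(1+|\xi|)^{-2d-4},
\end{equation}
and $\ft W$ vanishes on $\La^*$. Taylor's formula now gives the following.
If $h\in C_c^\infty$, and both $\ft h$ and $\nabla\ft h$ vanish on $\La^*$,
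then
\begin{equation}\label{eq:dominate}
|\ft h|\le C(h)\,\ft W .
\end{equation}

Fix also an even $\omega_0\in C_c^\infty(B(0,r))$ equal to $1$ on
$B(0,r/2)$.

\begin{lemma}\label{l:jets}
For $\mu\in\M\cup\{0\}$ let $a_\mu\in\RR$ and $b_\mu\in\RR^d$ have size at
most $\tau$. Suppose that
\[
a_{-\mu}=a_\mu,\quad b_{-\mu}=-b_\mu,\quad \sum a_\mu=0,\quad
\sum\mu\otimes b_\mu=0 .
\]
Then $J(x):=\sum_\mu\big(a_\mu+b_\mu\cdot(x-\mu)\big)\omega_0(x-\mu)$ is
even, and
\[
|J|\le C\tau,\qquad|\ft J|\le C\tau\,\ft W,
\]
with $C$ independent of the data.
\end{lemma}

\begin{proof}
The function $\ft J$ is a combination of $\ft\omega_0$ and its first
derivatives. The coefficients are multiples of the trigonometric sums
$\sum a_\mu e^{-2\pi i\mu\cdot\xi}$ and $\sum b_\mu e^{-2\pi i\mu\cdot\xi}$.
By the assumptions, these sums and their first derivatives vanish on $\La^*$.
Apply \eqref{eq:dominate} to a basis of the finite dimensional space of data.
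\end{proof}

\section{Lower bound from tiling}\label{sec:lower}

\subsection{The bound for a tile}

We first recall the classical case. Suppose $|P|=1$ and let
\[
g:=1_P*1_P,\qquad g(x)=|P\cap(P+x)|.
\]
Then $g(0)=\int g=1$, $\ft g\ge0$ and $g=0$ on $X$. Together with
\eqref{eq:packing}, this gives $\De(\inte 2P)=1$. Since $P$ tiles,
$\ft{1_P}$ vanishes on $\La^*\setminus\{0\}$.

The function $g$ is positive throughout $\inte2P$, so it is not admissible
for any smaller set. It also has a kink at each $\la\in\N$, which prevents us
from tilting the supporting hyperplane there. We now remove both defects.

\subsection{Bounds near a tile}\label{sec:near}

\begin{theorem}\label{th:main}
Let $P$ be a $2$-primitive parallelohedron with lattice $\La$, and let
$\eta>0$. For every sufficiently small $\rho>0$ there is $\e>0$ with the
following property. Let $\gamma'_\la\in\RR^d$ $(\la\in\N)$ satisfy
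\begin{equation}\label{eq:tilt}
\gamma'_{-\la}=-\gamma'_\la,\qquad|\gamma'_\la-\gamma_\la|\le\e,\qquad
\sum_{\la\in\N}\la\otimes\gamma'_\la=I .
\end{equation}
Let $\Om$ be a bounded, open, $0$-symmetric set with $\Om\cap\La=\{0\}$.
Suppose that $\Om$ contains $(2-\e)P$ and the caps
\begin{equation}\label{eq:caps}
\{\la+u~:~|u|\le\rho,\ \gamma'_\la\cdot u<-\e|u|^2\}\qquad(\la\in\N).
\end{equation}
Then $\De(\Om)=\det\La$. The supremum is attained by a $C^2$ function which
is supported in $(2+\eta)P$ and whose Fourier transform is positive off
$\La^*$.
\end{theorem}

\begin{proof}
After a dilation we may assume $|P|=\det\La=1$. The bound $\De(\Om)\le1$ is
Proposition \ref{prop:packing}. We must construct an admissible function of
integral $1$.

We shall perturb a smoothed $g$ by functions of the following kind. For
$\mu\in\M$ put
\[
U_\mu:=\inte(P+\mu)\cap\inte\big((1+\eta)P\big).
\]
For real $\psi\in C_c^\infty(U_\mu)$ with $\int\psi=1$, define
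\[
L_\mu\psi:=1_P*\big(\psi-\psi(\cdot+\mu)\big).
\]
Note that $(1_P*\psi)(y)=\int_{P+y}\psi$, and that $\psi(\cdot+\mu)$ is
compactly supported in $\inte P$. This gives four facts.
\begin{itemize}
\item[(L1)] $L_\mu\psi$ is smooth and supported in $(2+\eta)P$.
\item[(L2)] $L_\mu\psi=1_P*\psi$ on a neighborhood of $X$.
\item[(L3)] $L_\mu\psi$ equals $1$ near $\mu$, equals $-1$ near $0$, and
vanishes near all other points of $\La$.
\item[(L4)] The Fourier transform of $\psi-\psi(\cdot+\mu)$ vanishes on
$\La^*$.
\end{itemize}

The first lemma is the geometric core of the proof. It expresses by a test
function the fact that a facet neighbor cannot slide. It is dual to a
uniqueness statement for weak tilings, a notion due to Lev and Matolcsi
\cite{LM} and applied to Delsarte's problem in \cite{KLM}.

\begin{lemma}\label{l:facet}
For $\la\in\N$ and $m>0$ there is a real $\psi_\la\in C_c^\infty(U_\la)$ with
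$\int\psi_\la=1$ such that
\[
1_P*\psi_\la\le1\ \text{ on }X,\qquad
1_P*\psi_\la\le0\ \text{ on }X\setminus B(\la,m).
\]
\end{lemma}

\begin{proof}
Write $F=F_\la$ and $n=n_\la$. Call $T=P+y$ an \emph{outer} translate if
$y\in X$. Suppose that an outer translate contains a point $x\in\relint F$. A
hyperplane separating it from $P$ must then be the hyperplane of $F$. Hence
\begin{equation}\label{eq:contact}
x-y\in-F .
\end{equation}

Every facet $F_\mu$ meeting $-F$ has $n_\mu\cdot\la\le0$, because
$-F+\la\subset P$. The inequalities defining the other facets are strict on
$-F$. So there are $\tau_0>0$ and an open neighborhood $O$ of $-F$ such that
$z+\tau\la\in P$ whenever $z\in P\cap O$ and $0\le\tau\le\tau_0$.

By \eqref{eq:contact} and compactness, each $x\in\relint F$ has a
neighborhood such that, for its points $z$, the conditions $y\in X$ and
$z\in P+y$ force $z-y\in O$. Let $V$ be the union of these open
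neighborhoods. For every outer $T$ we get
\begin{equation}\label{eq:monotone}
z\in T\cap V\ \Longrightarrow\ z+\tau\la\in T\quad(0\le\tau\le\tau_0).
\end{equation}
Put $V^+:=V\cap\{x+s\la:x\in\relint F,\ 0<s<\tau_0\}$. This set is open. The
prism $F+[0,1]\la$ lies in $P+\la$, so after decreasing $\tau_0$ we have
$V^++[0,\tau_0]\la\subset U_\la$. For $0\le\beta\in C_c^\infty(V^+)$ and
$0<\tau\le\tau_0$, \eqref{eq:monotone} gives
\[
E_{\beta,\tau}(y):=\int_{P+y}\big(\beta(\cdot-\tau\la)-\beta\big)\ge0
\qquad(y\in X).
\]

Choose a nonempty relatively open $F_0\subset\relint F$ and $s_0>0$ such that
\[
Z:=\{x+s\la:x\in F_0,\ 0<s<s_0\}\subset V^+ .
\]
Choose $0\le\beta_0\in C_c^\infty(Z)$ with integral $1$. Let $Y$ be the
compact set of those $y\in X\setminus B(\la,m)$ for which $P+y$ meets
$\supp\beta_0$. We claim that for $y\in Y$ and $T=P+y$,
\begin{equation}\label{eq:entry}
\text{there are }z\in V^+\setminus T\text{ and }0<\tau\le\tau_0
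\text{ with }z+\tau\la\in\inte T.
\end{equation}

Suppose not. As $T$ meets the open set $Z$, some point $x+s\la\in Z$ is
interior to $T$. Then $x+s'\la\in T$ for all $0<s'<s$, and so $x\in T$. By
\eqref{eq:contact}, $T$ has the facet $F+v$ in the hyperplane of $F$, where
$v=y-\la\ne0$, and $x\in F+v$.

The set $\relint F$ meets $F+v$ but is not contained in it. It therefore
contains a point of the relative boundary of $F+v$. Being relatively open, it
also contains such a point $x_1$ in the relative interior of a ridge of $T$.
Near $x_1$,
\[
T=\{z:n\cdot(z-x_1)\ge0,\ n'\cdot(z-x_1)\le0\},
\]
where $n'$ is the outer normal of the other facet at this ridge. Lemma
\ref{l:geometry}(i), applied to $-\la$, gives $n'\cdot\la<0$.

Take $x_2\in\relint F$ close to $x_1$ with $n'\cdot(x_2-x_1)>0$. The point
$x_2+s\la$ is outside $T$ for small $s>0$. It is interior to $T$ when $s$ is
slightly larger than $n'\cdot(x_2-x_1)/|n'\cdot\la|$. If $x_2$ is close
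enough to $x_1$, these points lie in $V^+$. So \eqref{eq:entry} holds after
all.

By \eqref{eq:entry}, each $y\in Y$ has $E_{\beta,\tau}(y)>0$ for some $\tau$
and some small bump $\beta$. By compactness there are finitely many pairs
$(\beta_i,\tau_i)$, $i\ge1$, with $\sum E_{\beta_i,\tau_i}\ge1$ on $Y$, after
scaling the $\beta_i$. Now take
\[
\psi_\la:=\beta_0-\sum_{i\ge1}\big(\beta_i(\cdot-\tau_i\la)-\beta_i\big).
\qedhere
\]
\end{proof}

The next function supplies negativity along the boundary of $2P$.

\begin{lemma}\label{l:H}
There is an even function $H=1_P*\psi_H+h$, supported in $(2+\eta)P$, with
the following properties.
\begin{itemize}
\item[(i)] $\psi_H,h\in C_c^\infty$ are real and even, and $\ft\psi_H$,
$\ft h$, $\nabla\ft h$ vanish on $\La^*$.
\item[(ii)] $H(0)=0$, and $H(\mu+u)=-|u|^2$ for $\mu\in\M$ and small $u$.
\item[(iii)] $H\le0$ on $X$, and $H<0$ on $\partial(2P)\setminus\La$.
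\end{itemize}
\end{lemma}

\begin{proof}
If $y\in\partial(2P)$, then $P+y$ touches $P$, so its interior meets some
$U_\mu$. By compactness we can choose $0\le\beta_\mu\in C_c^\infty(U_\mu)$ of
integral $1$, with $\beta_{-\mu}(x)=\beta_\mu(-x)$, such that
\[
\Theta:=\sum_{\mu\in\M}1_P*\beta_\mu>0\quad\text{on }\partial(2P).
\]
We have $\Theta=1$ near each point of $\M$.

Let $\omega$ be smooth and even, with $0\le\omega<1$ off $0$ and
$\omega=1-|x|^2$ near $0$. Take its support so small that $\Theta=1$ on
$\M+\supp\omega$, and that this set lies in $(2+\eta)P$. Put
\[
h:=\sum_{\mu\in\M}\big(\omega(\cdot-\mu)-\omega\big),\qquad
H:=h-\sum_{\mu\in\M}L_\mu\beta_\mu .
\]
Near $X$ we have $H=\sum_\mu\omega(\cdot-\mu)-\Theta$. The assertions follow
from this, from (L1)--(L4), and from the formula
$\ft h=\ft\omega\sum_\mu(\cos2\pi\mu\cdot\xi-1)$.
\end{proof}

We now smooth $g$. Let $k=\zeta*\zeta$, where
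$\zeta\in C_c^\infty(B(0,1/2))$ is even and nonnegative with integral $1$.
Put $k_t=t^{-d}k(\cdot/t)$ and $\phi_t:=g*k_t$. For $\mu\in\M$ define
\[
R_\mu(u):=\phi_t(\mu+u)-\phi_t(\mu)
-\big(\nabla\phi_t(\mu)+\gamma_\mu\big)\cdot u .
\]
This is what remains of $\phi_t$ near $\mu$ once its value at $\mu$ is
changed to $0$ and its gradient to $-\gamma_\mu$.

\begin{lemma}\label{l:local}
There are $r_0,c_0,C>0$ such that for $0<t\le r_0$ and $\mu\in\M$,
\[
|\phi_t(\mu)|+|\nabla\phi_t(\mu)+\gamma_\mu|\le Ct .
\]
Moreover, whenever $|u|\le r_0$ and $\mu+u\in X$,
\begin{align}
R_\mu(u)&\le-c_0\min(|u|^2,t|u|)&&(\mu\in\N),\label{eq:Rfacet}\\
R_\mu(u)&\le Ct|u|^2,\qquad\|D^2\phi_t(\mu)\|\le Ct&&(\mu\notin\N).
\label{eq:Rother}
\end{align}
\end{lemma}

\begin{proof}
The function $g$ is Lipschitz, and it is log-concave by the Brunn--Minkowski
inequality. It is the volume of a polytope whose defining inequalities have
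right-hand sides affine in $x$. Hence it is piecewise polynomial on a finite
polyhedral subdivision. Near $\mu$ the pieces are cones with apex $\mu$. So
$g(\mu+u)$ is a finite sum of continuous, piecewise polynomial, positively
homogeneous functions $g_j(u)$ of degrees $j\ge1$. Almost everywhere,
$|\nabla g_j(u)|\le C|u|^{j-1}$.

\smallskip
\emph{Case $\mu\notin\N$.} By Hoffman's error bound for linear inequalities
\cite{Hof}, the set $P\cap(P+\mu+u)$ lies within distance $C|u|$ of
$P\cap(P+\mu)$. Lemma \ref{l:geometry}(ii) then gives $g(\mu+u)=O(|u|^3)$.
Thus $g_1=g_2=0$ and $|\nabla g(\mu+u)|\le C|u|^2$. It follows that
\[
\phi_t(\mu)=O(t^3),\qquad\nabla\phi_t(\mu)=O(t^2),\qquad
D^2\phi_t=O(t)\ \text{ on }B(\mu,t).
\]
This proves \eqref{eq:Rother} for $|u|\le t$. If $|u|\ge t$ and $\mu+u\in X$,
then $g(\mu+u)=0$. The gradient bound gives $\phi_t(\mu+u)\le Ct|u|^2$, and
\eqref{eq:Rother} follows again.

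\smallskip
\emph{Case $\mu=\la\in\N$.} Write $n=n_\la$, $F=F_\la$, $a=|F|$, and
$u=v-sn$ with $v\perp n$. Locally $X$ is the half-space $s\le0$. For $s>0$,
the set $P\cap(P+\la+u)$ lies in a slab of width $s$ along $F$. Integrating
its sections shows that $g_1=as_+$, and that
\begin{equation}\label{eq:slab}
\lim_{s\downarrow0}\frac{g(\la+v-sn)}s=|F\cap(F+v)|\le a-c|v|
\end{equation}
for small $v$. Hence
\[
g(\la+u)=as_++q(v,s)+q_3(u),\qquad q:=g_2,
\]
where $q$ and $q_3$ vanish for $s\le0$. We have $|\nabla q_3|\le C|u|^2$, and
therefore $|q_3|\le Cs_+|u|^2$. Since $k$ is even, it follows that
$\phi_t(\la)=O(t)$ and $\nabla\phi_t(\la)=-\frac a2n+O(t)=-\gamma_\la+O(t)$.

For $s>0$,
\[
\frac{q(v,s)}{as}=\lim_{\tau\downarrow0}\frac1\tau
\log\frac{g(\la+\tau u)}{\tau as}.
\]
So $q$ is concave in $v$. Fix a small $v\ne0$. By \eqref{eq:slab},
$q(\pm v,s)\le-cs|v|/2$ for small $s>0$, whereas $q(0,s)=O(s^2)$. The
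nonpositive measure $\partial_v^2q$ is therefore nonzero. By homogeneity its
support contains the origin.

As $k(0)>0$, the restriction $Q$ of $q*k$ to $n^\perp$ is concave and has
negative definite Hessian at $0$. Consequently
\[
Q(v)-Q(0)-\nabla Q(0)\cdot v\le-c\min(|v|^2,|v|).
\]

We now estimate $R_\la(v)$ for $v\perp n$. The term $as_+$ contributes
nothing. Since $(q*k_t)(v)=t^2Q(v/t)$, the term $q$ contributes at most
$-c\min(|v|^2,t|v|)$. The term $q_3$ contributes $O(t|v|^2)$. Indeed, for
$|v|\le t$ the Hessian of $q_3*k_t$ is $O(t)$. For $|v|\ge t$ we use
$|q_3|\le Cs_+|u|^2$ and $\nabla(q_3*k_t)(0)=O(t^2)$. So, for small $r_0$,
\begin{equation}\label{eq:tangent}
R_\la(v)\le-c\min(|v|^2,t|v|).
\end{equation}

Finally we move in the normal direction. Near $\la$ we have
$\partial_ng\le-a/2$ on $s>0$, and $\partial_ng=0$ on $s<0$. Thus for
$\sigma\ge0$,
\[
\partial_n\phi_t(\la+v+\sigma n)\le-\frac a2\int_{n\cdot z>\sigma}k_t(z)\,dz .
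\]
Integrating in $\sigma$, and decreasing $r_0$ once more, we obtain
\[
R_\la(v+\sigma n)-R_\la(v)\le-c\min(\sigma,t)+Ct\sigma
\le-\tfrac c2\min(\sigma,t).
\]
Together with \eqref{eq:tangent}, this proves \eqref{eq:Rfacet}.
\end{proof}

\noindent\emph{End of the proof of Theorem \ref{th:main}.}
Let $H$ be as in Lemma \ref{l:H}. For $r>0$ put
$X_r:=X\cap(2P+\overline{B(0,r)})$. Fix $r\le r_0$ so small that the
following hold.
\begin{itemize}
\item $B(0,2r)\subset\inte P$ and $2P+\overline{B(0,r)}\subset(2+\eta)P$.
\item All lattice points within $2r$ of $2P$ belong to $\M\cup\{0\}$.
\item $H(x)\le-c\,\dist(x,\La)^2$ on $X_r$, for some $c>0$.
\end{itemize}
Use this $r$ to define $w$, $W$ and $\omega_0$. Below, $t<r/2$, and the
constants $A$, $B$, $m$, $t$ are chosen in this order.

\smallskip
\emph{Step 1: values and gradients.} We have
$\ft\phi_t(\xi)=\ft{1_P}(\xi)^2\,\ft k(t\xi)$. This function has double zeros
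on $\La^*\setminus\{0\}$. At $0$ it has value $1$ and gradient $0$. Poisson
summation gives
\[
\sum_{\la\in\La}\phi_t(x+\la)=1,\qquad
\sum_{\la\in\La}(x+\la)\phi_t(x+\la)=0 .
\]
Differentiating the second identity at $x=0$, we find
$\sum\la\otimes\nabla\phi_t(\la)=-I$. In view of \eqref{eq:eutaxy}, Lemma
\ref{l:jets} applies to the data
\[
a_0=1-\phi_t(0),\quad b_0=0,\qquad a_\mu=-\phi_t(\mu),\quad
b_\mu=-\gamma_\mu-\nabla\phi_t(\mu)\quad(\mu\in\M).
\]
By Lemma \ref{l:local} these data are $O(t)$. Let $J_t$ be the resulting
function. Then
\[
|\ft J_t|\le C_0t\,\ft W,\qquad(\phi_t+J_t)(\mu+u)=R_\mu(u)
\quad(\mu\in\M,\ |u|\le r/2).
\]
On $X$ we have $\phi_t+J_t=O(t)$, and this function vanishes on
$X\setminus X_r$. Together with Lemma \ref{l:local}, this yields
\[
\phi_t+J_t\le C_1t\,\dist(x,\La)^2\quad\text{on }X_r .
\]
The constants $C_0$ and $C_1$ do not depend on $t$. We can therefore fix $A$
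such that, for all small $t$,
\begin{equation}\label{eq:A}
\phi_t+J_t+tAH\le-t\,\dist(x,\La)^2\quad\text{on }X_r,
\end{equation}
and such that the left side has negative definite Hessian at every point of
$\M\setminus\N$. We also require $AH\le-\dist(x,\La)^2$ on $X_r$.

\smallskip
\emph{Step 2: the function and its sign.} Put $B:=C_0+A\,C(h)+1$, with $C(h)$
from \eqref{eq:dominate}. Take $C_2$ with $1-w(u)\le C_2|u|^2$, and fix
$m\le r/2$ with $BC_2m\le c_0$. Take the $\psi_\la$ of Lemma \ref{l:facet}
for this $m$, choosing $\psi_{-\la}(x)=\psi_\la(-x)$. Define
\[
\Pi:=\sum_{\la\in\N}L_\la\psi_\la,\qquad
f:=\phi_t+J_t+tAH+tB(W+\Pi).
\]
The function $f$ is even, of class $C^2$, and supported in $(2+\eta)P$. By
(L3), $W+\Pi$ and its gradient vanish at all lattice points. Near
$\M\setminus\N$ it vanishes identically. Hence
\begin{equation}\label{eq:jets}
f(0)=1,\qquad f(\mu)=0,\quad\nabla f(\mu)=-\gamma_\mu\quad(\mu\in\M),
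\end{equation}
and $f$ has a strict local maximum at each point of $\M\setminus\N$.

On $X$, outside the balls $B(\la,m)$ with $\la\in\N$, both $W$ and $\Pi$ are
nonpositive. If $\la+u\in X$ and $|u|<m$, then
$W+\Pi\le1-w(u)\le C_2|u|^2$. When $BC_2t\le c_0$, our choice of $m$ and
\eqref{eq:Rfacet} give
\[
R_\la(u)+tBC_2|u|^2\le0 .
\]
In this region, therefore, $f\le tAH$. Combining this with \eqref{eq:A}, we
obtain
\begin{equation}\label{eq:sign}
f\le0\ \text{ on }X,\qquad f\le-t\,\dist(x,\La)^2\ \text{ on }X_r .
\end{equation}

\smallskip
\emph{Step 3: positive definiteness.} Write $AH+B\Pi=1_P*\psi+Ah$. Here
$\psi\in C_c^\infty$ is real, even and independent of $t$. By (L4) and Lemma
\ref{l:H}, $\ft\psi$ vanishes on $\La^*$. Hence
\[
|\ft\psi(\xi)|\le C_N\,\delta(\xi)(1+|\xi|)^{-N}\quad\text{for every }N.
\]
By the choice of $B$,
\[
\ft f\ge\ft{1_P}^{\,2}\,\ft k(t\xi)+t\,\ft{1_P}\,\ft\psi+t\,\ft W .
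\]
Take $c_1>0$ such that $\ft k\ge1/2$ on $B(0,c_1)$. If $|\xi|<c_1/t$, then
completing the square and using \eqref{eq:W} gives
\[
\tfrac12\ft{1_P}^{\,2}+t\,\ft{1_P}\,\ft\psi\ge-\tfrac12t^2\ft\psi^{\,2}
\ge-Ct^2\,\ft W .
\]
If $|\xi|\ge c_1/t$ and $t$ is small, the point of $\La^*$ nearest to $\xi$
is not $0$. So $|\ft{1_P}(\xi)|\le C\delta(\xi)$, and
\[
t\,|\ft{1_P}\,\ft\psi|\le Ct(1+|\xi|)^{-1}\,\ft W\le Ct^2\,\ft W .
\]
Also $\ft k\ge0$ everywhere. We can now fix $t$ so small that all the above
holds and
\begin{equation}\label{eq:positive}
\ft f\ge\tfrac t2\,\ft W .
\end{equation}
All terms of $f$ other than $\phi_t$ have integral $0$, so $\int f=1$.

\smallskip
\emph{Step 4: tilting the hyperplanes and shrinking the set.} Let
$\gamma'_\la$ satisfy \eqref{eq:tilt}. Apply Lemma \ref{l:jets} with
$b_\la=\gamma_\la-\gamma'_\la$ for $\la\in\N$, and with all other data zero.
Call the result $J'$, and put $f':=f+J'$.

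Then $f'(0)=\int f'=1$. For $\la\in\N$ we have $f'(\la)=0$ and
$\nabla f'(\la)=-\gamma'_\la$. For small $\e$, \eqref{eq:positive} gives
$\ft{f'}\ge\frac t4\ft W$. So $f'$ is positive definite, and its Fourier
transform is positive off $\La^*$. It remains to show that
$\{f'>0\}\subset\Om$.

By \eqref{eq:jets} and \eqref{eq:sign}, the Hessian $D^2f(\la)$ is negative
definite on $\gamma_\la^\perp$ for $\la\in\N$. Hence there are $\theta,C>0$
such that
\[
\tfrac12D^2f(\la)[u,u]\le-3\theta|u|^2+C(\gamma_\la\cdot u)^2 .
\]
Note that $J'$ is affine on $B(\la,r/2)$. Put $\ell=\gamma'_\la\cdot u$. For
all small $\rho<r/2$ and small $\e\le\theta$, Taylor's formula gives
\[
f'(\la+u)\le-\ell+C\ell^2-2\theta|u|^2,\qquad C|\ell|\le\tfrac12
\qquad(|u|\le\rho).
\]
The right side is nonpositive if $\ell\ge-\e|u|^2$. So, within these balls,
$f'$ can be positive only in the caps \eqref{eq:caps}.

Fix such a $\rho$, and let $S:=\RR^d\setminus\bigcup_{\la\in\N}B(\la,\rho)$.
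Every point of the compact set $S\cap\partial(2P)$ has a neighborhood on
which $f\le0$. For points outside $\La$ this follows from \eqref{eq:sign}.
For points of $\M\setminus\N$ it follows from the local maximum. Thus
\[
f\le0\quad\text{on }S\setminus(2-\e)P
\]
when $\e$ is small.

The correction $J'$ is $O(\e)$, and it is supported in the balls $B(\la,r)$,
$\la\in\N$. By \eqref{eq:sign} and continuity, $f\le-t\rho^2/2$ on the part
of $S\setminus(2-\e)P$ inside these balls, again for small $\e$. Hence
$f'\le0$ on $S\setminus(2-\e)P$ as well. So $f'$ is admissible for $\Om$, and
$\int f'=1$.
\end{proof}

\subsection{Truncated tiles and smooth bodies}

The first application needs no tilting.

\begin{corollary}\label{cor:trunc}
Let $P$ be a $2$-primitive parallelohedron. There is $\e_0>0$ with the
following property. Let $K\subset P$ be a $0$-symmetric convex body
containing every point of $P$ at distance at least $\e_0$ from the ridges.
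Then $K$ is sharp, and
\[
\De(\inte2K)=|P|,\qquad\delta_T(K)=\delta_L(K)=|K|/|P| .
\]
Up to translation, $K+\La$ is the only densest periodic packing.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main} with $\gamma'_\la=\gamma_\la$, and with $\rho$ so
small that the closed balls of radius $\rho$ about the facet centers miss the
ridges. For small $\e_0$, the set $\inte2K$ contains $(2-\e)P$ and the caps
\eqref{eq:caps}. Uniqueness follows from Proposition \ref{prop:packing}.
\end{proof}

For an open set of bodies we need a tile with few facets, so that the optimal
lattice keeps all its contacts when the body is perturbed. The argument uses
the classical Lagrange multiplier condition for extreme lattices.

\begin{proof}[Proof of Theorem \ref{th:open}]
Let $\La=A_d=\{x\in\ZZ^{d+1}:\sum x_i=0\}$. Its Voronoi cell is
\[
P=\{x:|x_i-x_j|\le1\text{ for all }i,j\},
\]
and $\N=\{e_i-e_j:i\ne j\}$; see \cite[Chapter 21]{CS}.

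We check that $P$ is $2$-primitive. At a point $x$ in the relative interior
of a ridge, exactly three coordinates are extreme: two maximal and one
minimal, or the reverse. Suppose $x-\la\in P$ with $0\ne\la\in\La$. Comparing
a positive and a negative coordinate of $\la$ shows that $\la$ has entries
$0,\pm1$. It also shows that $+1$ occurs only at maximal coordinates of $x$,
and $-1$ only at minimal ones. There are exactly two such $\la$, as required.

The $\binom{d+1}2$ tensors $\la\otimes\la$, with $\la\in\N$ taken up to sign,
are linearly independent. Also $\sum_{\N}\la\otimes\la=2(d+1)I$. By symmetry
and \eqref{eq:eutaxy}, $\gamma_\la=\la/(2d+2)$.

Fix $\rho\le1/4$ and $\e\le\eta/(1+\eta)$ as in Theorem \ref{th:main}. Then
$(2+\eta)P\subset(1+\eta)(2-\e)P$, so (iii) will follow whenever that theorem
applies.

\smallskip
\emph{The bodies $K_p$.} Consider the norm
\[
N_p(x):=\Big(\frac1{2^p+2(d-1)}\sum_{i<j}|x_i-x_j|^p\Big)^{1/p}.
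\]
Its unit ball is a dilate of $K_p$. For $\la\in\N$, direct computation gives
\[
N_p(\la)=1,\qquad\nabla N_p(\la)=\la/2=(d+1)\gamma_\la .
\]
By strict convexity, $\{N_p\le1\}$ lies in $2P$ and meets $\partial(2P)$ only
in $\N$. Thus $N_p>1$ on $\La\setminus(\N\cup\{0\})$.

As $p\to\infty$, $N_p$ tends locally uniformly to $\frac12\max|x_i-x_j|$. On
the closed ball of radius $1/4$ about $e_i-e_j$, the difference $x_i-x_j$
exceeds $1.6$, and all other differences are below $1.4$ in modulus. So on
this ball $N_p$ tends to the linear function $\frac12(x_i-x_j)$ in $C^2$. For
all large $p$, therefore, $N=N_p$ satisfies
\begin{equation}\label{eq:N}
N<1\ \text{ on }(2-\e)P,\qquad
\|D^2N\|<\e\ \text{ on }\overline{B(\la,\rho)}\quad(\la\in\N).
\end{equation}

Suppose that a norm $N$ satisfies \eqref{eq:N} and $N(\la)=1$. Let
$\gamma'_\la=c_\la\nabla N(\la)$ with $0<c_\la\le1$. By Taylor's formula,
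$\{N<1\}$ then contains the cap \eqref{eq:caps}. So Theorem \ref{th:main} and
Proposition \ref{prop:packing} prove all the assertions for $K_p$.

\smallskip
\emph{Nearby bodies.} Fix such a $p$. Let $\mathcal U$ be a small compact
neighborhood of $I$ in the group of invertible linear maps. For a norm $N$
close to $N_p$ in $C^2$, consider the problem
\begin{equation}\label{eq:min}
\text{minimize }\det T\quad\text{over }T\in\mathcal U
\text{ with }N(T\la)\ge1\ \ (\la\in\N).
\end{equation}
If $\mathcal U$ is small and $N$ is close to $N_p$, then $N(T\mu)>1$ for all
$T\in\mathcal U$ and all $\mu\in\La\setminus(\N\cup\{0\})$. So every feasible
$T\La$ meets $\{N<1\}$ only in $0$.

For $N=N_p$, the uniqueness just proved shows that $I$ is the only minimizer.
As $N\to N_p$, some multiple $(1+o(1))I$ is feasible. By compactness, the
minimizers $T$ of \eqref{eq:min} tend to $I$.

Put $N':=N\circ T$ for such a minimizer. The tensors
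$\la\otimes\nabla N'(\la)$, taken up to the sign of $\la$, are close to
$\frac12\la\otimes\la$. They are therefore linearly independent. The Lagrange
multiplier rule gives numbers $c_\la=c_{-\la}$ with
\[
\sum_{\la\in\N}c_\la\,\la\otimes\nabla N'(\la)=I,\qquad
c_\la=0\ \text{ whenever }N'(\la)>1 .
\]
By linear independence, $c_\la\to1/(d+1)$ as $N\to N_p$. Hence, for $N$ close
enough to $N_p$, we have $0<c_\la\le1$ and $N'(\la)=1$ for every $\la\in\N$.

The vectors $\gamma'_\la:=c_\la\nabla N'(\la)$ then satisfy \eqref{eq:tilt}.
The strict inequalities \eqref{eq:N} persist for $N'$. So Theorem
\ref{th:main} and Proposition \ref{prop:packing} apply to $\Om=\{N'<1\}$.
Mapping back by $T$ proves (i)--(iii) for the body with $\inte2K=\{N<1\}$.
Its optimal lattice is $T\La$.
\end{proof}

\begin{remark}
Some hypothesis on the ridges is necessary in Corollary \ref{cor:trunc}.
Cutting two opposite corners off a square, however slightly, produces a
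hexagon that tiles with a lattice of smaller determinant. So the Delsarte
constant drops at once.
\end{remark}

\begin{remark}
The proof does not give explicit values for $\e$ or for the threshold in $p$.
It gives openness in the $C^2$ topology only, because the caps
\eqref{eq:caps} require a curvature bound at the contact points. The extremal
functions take negative values outside $\Om$, so we make no claim about the
Tur\'an constants of these bodies.
\end{remark}

\end{document}
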